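\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\spinc}{\operatorname{Spin}^c}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title[The enhanced Euler characteristic in every eigenspace]{The enhanced Euler characteristic of instanton Floer homology in every eigenspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed 3-manifold with an admissible bundle, we split instanton Floer homology canonically over spin$^c$ structures and prove that the Euler characteristic of each summand is the value of Turaev's torsion function, with no ambiguity of sign or shift. Sutured instanton homology is the extremal part of this group for a closure, and on that part the identity reduces to the formula of Li and Ye for the enhanced Euler characteristic. The proof uses a structure theorem for cobordism maps that needs no simple type hypothesis. As applications, we bound from below the number of flat connections and the dimension of twisted framed instanton homology.
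\end{abstract}
\maketitle

\section{Introduction}

A pair $(Y,w)$, consisting of a closed 3-manifold and a closed 1-submanifold, is \textbf{admissible} if $w$ meets some closed oriented surface in an odd number of points. Such a pair has an instanton Floer homology $I_*(Y)_w$. We write $I(Y)_w$ for the generalized $2$-eigenspace of the point operator $\mu(\pt)$, which is exactly half of $I_*(Y)_w$. Kronheimer and Mrowka \cite{KM2} defined the sutured instanton homology $SHI(M,\gamma)$ from a closure $(Y,R,w)$ of $(M,\gamma)$, as the generalized eigenspace of $\mu(R)$ in $I(Y)_w$ for the largest possible eigenvalue $2g(R)-2$.

Eigenvalues of surface operators do not see torsion in first homology. Li and Ye \cite[Theorem 1.1]{LY} overcame this for $SHI$ by drilling out a tangle. They split $SHI(M,\gamma)$ along the whole group $H=H_1(M)$ and showed that
\begin{equation}\label{eq:LY}
\sum_{h\in H}\chi(SHI(M,\gamma,h))\cdot h=\chi(SFH(M,\gamma))\in\Z[H]/\pm H.
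\end{equation}
The right side is a Reidemeister torsion \cite{FJR}. In Seiberg--Witten and Heegaard Floer theory, the relation with torsion is also known for closed manifolds, one spin$^c$ structure at a time \cite{MT,T1,OS}. In comparison, (\ref{eq:LY}) has two limitations.
\begin{enumerate}
\item It concerns only the extremal eigenspace. The bypass triangles used in its proof are not available on the rest of $I(Y)_w$, where $\mu(\pt)$ can have long Jordan blocks.
\item The summands are defined through an auxiliary tangle, and the formula holds only up to a sign and a shift.
\end{enumerate}

Our main result treats all of $I(Y)_w$ and involves no choices. For $b_1(Y)>0$, let $T_Y:\spinc(Y)\to\Z$ be Turaev's torsion function. When $b_1(Y)=1$ we use the finitely supported version; see Section \ref{sec:torsion}. We normalize $T_Y$ and the mod 2 grading so that both sides of (\ref{eq:main}) equal $1$ at the torsion spin$^c$ structure of $T^3$.

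\begin{thm}[Main theorem]\label{thm:main}
Suppose $(Y,w)$ is an admissible pair. Then there is a canonical decomposition
\[I(Y)_w=\bigoplus_{\fs\in\spinc(Y)}I(Y,\fs)_w\]
into $\Z/2$-graded subspaces. Each summand is preserved by $\mu(\pt)$ and by $\mu(h)$ for $h\in H_2(Y)$, and $\mu(h)-\langle c_1(\fs),h\rangle$ is nilpotent on $I(Y,\fs)_w$. For every $\fs$,
\begin{equation}\label{eq:main}
\chi(I(Y,\fs)_w)=T_Y(\fs).
\end{equation}
\end{thm}

\begin{rem}
Some coarser forms of (\ref{eq:main}) were known. Kronheimer and Mrowka \cite{KM3} and Lim \cite{Lim} recovered the Alexander polynomial of a knot in $S^3$ from the eigenspaces of a capped Seifert surface; see also Donaldson \cite{D1}. Poudel \cite{P} identified the total Euler characteristic with Lescop's invariant.
\end{rem}

The decomposition is characterized by its behavior under cobordisms. A cobordism $(W,\nu)$ between admissible pairs gives a power series $D_W(v)$ in $v\in H_2(W;\C)$, whose coefficients are maps between the Floer groups. A homomorphism $\kappa:H_2(W)\to\Z$ is \textbf{characteristic} if $\kappa(h)\equiv h\cdot h \pmod 2$ for all $h$.

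\begin{thm}\label{thm:cob}
Suppose $(W,\nu):(Y_0,w_0)\to(Y_1,w_1)$ is a cobordism between admissible pairs.
\begin{enumerate}
\item There is a unique finite expansion
\[D_W(v)=e^{v\cdot v/2}\sum_\kappa e^{\kappa(v)}P_\kappa(v),\]
where each $\kappa$ is characteristic and each $P_\kappa$ is a polynomial.
\item If $P_\kappa(v)$ has a nonzero component from $I(Y_0,\fs_0)_{w_0}$ to $I(Y_1,\fs_1)_{w_1}$, then some $\ft\in\spinc(W)$ restricts to $\fs_0$ and $\fs_1$ and satisfies $c_1(\ft)=\kappa$ on $H_2(W)$.
\end{enumerate}
The decompositions in Theorem \ref{thm:main} are the only ones for which (2) holds for all cobordisms.
\end{thm}

\begin{rem}
For closed 4-manifolds, the analogue of (1) is due to Kronheimer and Mrowka \cite{KM1} in simple type and to Mu\~noz \cite{M2} in general. The idea of using such an expansion to split cobordism maps is due to Baldwin and Sivek \cite{BS}, who carried it out for framed instanton homology.
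\end{rem}

The instanton theorem of Li and Ye is the extremal case of Theorem \ref{thm:main}.

\begin{cor}\label{cor:sutured}
Suppose $(Y,R,w)$ is a closure of a balanced sutured manifold $(M,\gamma)$. Then
\[SHI(M,\gamma)=\bigoplus_{\langle c_1(\fs),[R]\rangle=2g(R)-2}I(Y,\fs)_w.\]
For a suitable closure, these summands can be grouped along $H_1(M)$ so that (\ref{eq:LY}) holds.
\end{cor}

Let $I^\sharp(Y,w)$ be the framed instanton homology twisted by $w$. When $b_1(Y)>0$, the right side of (\ref{eq:LY}) vanishes for $M=Y\setminus B^3$, so it gives no lower bound for framed homology. Theorem \ref{thm:main} does give one.

\begin{cor}\label{cor:bounds}
Suppose $(Y,w)$ is admissible. Then
\[\dim I_*(Y)_w\ge 2\sum_\fs|T_Y(\fs)|\quad\text{and}\quad \dim I^\sharp(Y,w)\ge 2\,\#\{\fs: T_Y(\fs)\ne0\}.\]
If the representations $\pi_1(Y\setminus w)\to SU(2)$ sending the meridians of $w$ to $-1$ are all nondegenerate, then they form at least $2\sum_\fs|T_Y(\fs)|$ conjugacy classes.
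\end{cor}

\begin{exmp}
Let $Y$ be a circle bundle of Euler number $e$ over a surface of genus $g\ge2$, with $|e|\ge 2g-1$. The values of $T_Y$ are the coefficients of $\pm(t-1)^{2g-2}$, where $t$ is the fibre class. Since $t$ is torsion, every eigenspace of the surface operators has Euler characteristic zero. Nevertheless $\dim I(Y)_w\ge 4^{g-1}$ for every admissible $w$.
\end{exmp}

\begin{rem}
Recent work strengthens (\ref{eq:LY}) in another direction. Baldwin, Li, Sivek, and Ye \cite{BLSY} construct a spectral sequence from knot Floer homology to instanton knot homology, and the preprint \cite{Iso} announces an isomorphism $SHI\cong SFH$. These are statements about extremal eigenspaces, and we do not use them. We prove no isomorphism between $I(Y,\fs)_w$ and a twisted version of $HF^+(Y,\fs)$. We also do not compare the summands in Corollary \ref{cor:sutured} for different closures, or with the summands defined by tangles.
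\end{rem}

\subsection{Organization and sketch of the proofs}

Section \ref{sec:background} lists the results from gauge theory that we use.

In Section \ref{sec:decomposition} we prove Theorem \ref{thm:cob}. A surface of large positive square forces a differential equation on $D_W$, which gives the expansion when $b^+(W)>0$. We remove this condition by composing with a cobordism that has $b^+=1$ and induces an injection. If $H_1(W)$ is torsion-free, characteristic classes are the same as spin$^c$ structures, and the images of the maps $P_\kappa$ define the summands. Handles with very large framings supply enough such cobordisms. They play the role of the highly twisted sutures in \cite{LY}.

In Section \ref{sec:torsion} we show that Turaev torsion satisfies the linear relation of a surgery triangle.

In Section \ref{sec:proof} we prove (\ref{eq:main}) after evaluating both sides at a character. Crossing changes in a surgery link reduce the problem to connected sums of circle bundles, where we compute directly. Skein arguments of this kind go back to \cite{MT,FS2,KM3,Lim}. Here they must preserve both a torsion character and an admissible bundle, so we use links with two colors.

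The corollaries are proved in Section \ref{sec:applications}.

\subsection{Conventions}
Manifolds are compact and oriented, except that the bundle data $w$ and $\nu$ are unoriented. Three-manifolds and cobordisms are connected. Ordinary homology has integer coefficients and Floer homology has complex coefficients. We identify $H_1(Y)$ with $H^2(Y)$. A closed oriented surface is \textbf{odd} if it has odd intersection with $w$, or with $\nu$ in a cobordism. We write $C_{g,e}$ for the circle bundle of Euler number $e$ over the closed surface $\Sigma_g$ of genus $g$.

\section{Instanton homology of admissible pairs}\label{sec:background}

In this section, we recall known properties of $I(Y)_w$ and draw two simple consequences. General references are \cite{D2}, \cite[Section 7]{KM2}, and \cite{S}.

\subsection{Notations, gradings, and eigenvalues}

Put $u=\mu(\pt)-2$, a nilpotent operator on $I(Y)_w$. For a cobordism $(W,\nu)$, let $D_W(v)$ be the cobordism map with $e^{\mu(v)}$ inserted, and put $I(W)=D_W(0)$. These maps commute with $u$ and are defined up to one overall sign. The product cobordism gives $e^{\mu(v)}$, and
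\begin{equation}\label{eq:compose}
D_{W_2\circ W_1}(v_1+v_2)=\pm D_{W_2}(v_2)D_{W_1}(v_1).
\end{equation}
A mod 2 homology in $Y\times[0,1]$ from $w$ to $w'$ induces an isomorphism $I(Y)_w\cong I(Y)_{w'}$.

There is an absolute $\Z/2$-grading (see \cite{Fr,KM3}) in which $D_W$ has degree
\[\iota(W)=\tfrac12\big(\chi(W)+\sigma(W)+b_1(Y_0)-b_1(Y_1)\big)\]
for $W:Y_0\to Y_1$, and in which $I(T^3)_w\cong\C$ is even. Other conventions in use differ from this one by a shift depending only on $b_1(Y)$. If $X$ is a 2-handlebody bounded by $Y_0$ and $W$ consists of 2-handles, then
\begin{equation}\label{eq:degree}
\iota(W)=b^+(X\cup W)-b^+(X).
\end{equation}

\begin{thm}[{\cite{M1}, \cite[Corollary 7.2]{KM2}}]\label{thm:eigen}
Suppose $S\subset Y$ is a connected odd surface of genus $g\ge1$. Then the eigenvalues of $\mu(S)$ on $I(Y)_w$ are even integers of absolute value at most $2g-2$.
\end{thm}

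If $Y$ contains an odd sphere, there are no flat connections and $I(Y)_w=0$.

\begin{thm}[\cite{M1}]\label{thm:ring}
Let $w=S^1\times\pt$. The quotient of $I_*(S^1\times\Sigma_g)_w$ by an involution of degree four is a ring whose unit is the relative invariant of $D^2\times\Sigma_g$. It is generated by $\alpha=2\mu(\Sigma_g)$, $\beta=-4\mu(\pt)$, and the classes $\mu(c)$ for $c\in H_1(\Sigma_g)$. Its quotient by the classes $\mu(c)$ is $\C[\alpha,\beta]/(p_g,p_{g+1})$, where
\[p_0=1,\qquad p_1=\alpha,\qquad p_{r+1}=\alpha p_r+r^2(\beta+(-1)^r8)p_{r-1}.\]
\end{thm}

For a knot $K\subset S^3$, let $T^3_K$ be the union of its exterior with $F\times S^1$, where $F$ is a once-punctured torus, $\partial F$ is glued to the longitude, and $S^1$ to the meridian. Let $w\subset F$ be a nonseparating curve, and let $S$ be the union of $F$ and a Seifert surface.

\begin{thm}[\cite{KM3,Lim}]\label{thm:alex}
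Let $\chi_j$ be the Euler characteristic of the generalized $2j$-eigenspace of $\mu(S)$ in $I(T^3_K)_w$. Then $\sum_j\chi_jt^j=\Delta_K(t)$, the symmetric Alexander polynomial with $\Delta_K(1)=1$.
\end{thm}

\subsection{Exact triangles}

Suppose $K\subset Y$ is a framed knot with exterior $Z$. The \textbf{triad} of $K$ consists of $Y_\infty=Y$ and the surgeries $Y_0$ and $Y_1$. Write $K_i\subset Y_i$ for the core of the filling.

\begin{thm}[{Floer; see \cite[Theorem 2.1]{S}}]\label{thm:triangle}
Suppose $w\subset Z$, and $Z$ contains a closed odd surface. Then the three 2-handle cobordisms induce an exact triangle
\[I(Y_\infty)_{w}\to I(Y_0)_{w+K_0}\to I(Y_1)_w\to I(Y_\infty)_w.\]
\end{thm}

By adding curves on $\partial Z$ to $w$, we get the same triangle with the core added to $w$ at any one vertex, or at all three vertices. In particular, the bundle at one vertex can be prescribed.

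\begin{thm}[{\cite{Fu}, \cite[Section 7.4]{D2}, \cite[Section 9]{S}}]\label{thm:sum}
Suppose $(Y,w)$ and $(Y',w')$ are admissible, and put $V=I(Y)_w\otimes I(Y')_{w'}$. Then there is an exact triangle
\[V\xrightarrow{u\otimes1-1\otimes u}V\xrightarrow{J}I(Y\#Y')_{w+w'}\xrightarrow{J'}V,\]
where $J$ and $J'$ are induced by the 1-handle and 3-handle cobordisms, and the sum of their degrees is odd.
\end{thm}

\begin{lem}\label{lem:handle}
Let $i:I(Y)_w\to I(Y\#(S^1\times S^2))_w$ be the 1-handle map, and let $c=S^1\times\pt$. Then the target is spanned by the images of $i$ and $\mu(c)i$.
\end{lem}
\begin{proof}
Let $j$ be the 3-handle map. Inserting $\mu(c)$ has the same effect as surgery on the loop $c$, up to a nonzero factor \cite[Theorem 7.16]{D2}. Hence $j\mu(c)i$ is invertible. Since $\mu(c)^2=0$, the map $(\xi,\xi')\mapsto i\xi+\mu(c)i\xi'$ is injective. The triangle for an unknot bounds the dimension of the target by $2\dim I(Y)_w$.
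\end{proof}

\subsection{Blow-ups}

Let $\sigma$ be the Weierstrass function with $g_2=4(y^2/3-1)$ and $g_3=(8y^3-36y)/27$, and let $\sigma_3$ be its companion for the root $-y/3$. Put
\[\mathsf B(y,s)=e^{-ys^2/6}\sigma_3(s),\qquad \mathsf S(y,s)=e^{-ys^2/6}\sigma(s).\]

\begin{thm}[\cite{FS1}]\label{thm:blowup}
Let $E$ be the exceptional sphere in $W\#\cpb$. Then
\[D_{W\#\cpb}(v+sE)=\pm\mathsf B(\mu(\pt),s)D_W(v).\]
If $E$ is added to $\nu$, the same holds with $\mathsf S$ in place of $\mathsf B$.
\end{thm}

This is a local relation, proved by stretching necks around spheres in the interior. It applies to cobordisms because admissible ends exclude reducible connections; compare \cite{BS}.

\begin{lem}\label{lem:theta}
Let $\cR=\C[u]/u^N$ and $y=2+u$. Over $\cR$, each of $e^{s^2/2}\mathsf B$ and $e^{s^2/2}\mathsf S$ is a finite sum $\sum_{k\text{ odd}}b_k(s)e^{ks}$ with $b_k\in\cR[s]$. The polynomials $b_{\pm1}$ are units, and the others are divisible by $u$.
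\end{lem}
\begin{proof}
At $y=2$ the Weierstrass curve has a node and $-y/3$ is the simple root. The classical product formulas give
\begin{align*}
\mathsf B&=e^{\theta s^2}\cosh(\lambda s)\prod_{j\ge1}\frac{(1+q^je^{2\lambda s})(1+q^je^{-2\lambda s})}{(1+q^j)^2},\\
\mathsf S&=e^{\theta s^2}\frac{\sinh(\lambda s)}{\lambda}\prod_{j\ge1}\frac{(1-q^je^{2\lambda s})(1-q^je^{-2\lambda s})}{(1-q^j)^2},
\end{align*}
where $\theta,\lambda,q$ are holomorphic near $y=2$ and take the values $-\frac12,1,0$ there. Over $\cR$ the products are finite, and $e^{(\theta+1/2)s^2}$ and $e^{(\lambda-1)s}$ are polynomials. Modulo $u$ the two sums become $\cosh s$ and $\sinh s$, which proves the last assertion.
\end{proof}

\section{Decomposition associated to cobordisms}\label{sec:decomposition}

In this section, we construct the summands and prove Theorem \ref{thm:cob}.

\subsection{Basic classes}

Put $f_W(v)=e^{-v\cdot v/2}D_W(v)$. Let $N\ge1$ be such that $u^N=0$ at one end of $W$, so that the coefficients of $f_W$ lie in a module over $\cR=\C[u]/u^N$.

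\begin{lem}\label{lem:ode}
Suppose $h\in H_2(W)$ is represented by a connected surface of genus $g\ge1$, and $n=h\cdot h\ge2N$. Put $\Pi(X)=\prod_{|j|<g}(X-2j)$. Then for each of $k=\pm(n-2N)$, a power of $\Pi(\partial_h-k)$ annihilates $f_W$.
\end{lem}
\begin{proof}
Blow up $n$ points of the surface to get $\widehat W$. The proper transform $\Sigma$ has class $h-\sum E_i$ and square zero. Adding $E_1$ to $\nu$ if necessary, we make $\Sigma$ odd.

Cut out a neighborhood $D^2\times\Sigma$. Every class in $\Sigma^\perp$ comes from the complement, so by the gluing law an insertion of $\Sigma$ acts as $\mu(\Sigma)$ on the relative invariant of $D^2\times\Sigma$. Only the component of this invariant in the $2$-eigenspace contributes, because the point operator can be moved between the ends. The quadratic form on $\Sigma^\perp$ is invariant under translation by $\Sigma$. Hence, by Theorem \ref{thm:eigen}, a power of $\Pi(\partial_\Sigma)$ annihilates the restriction of $f_{\widehat W}$ to $\Sigma^\perp$.

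Write the points of $\Sigma^\perp$ as $v+\sum s_iE_i$, where
\[s_i=r_i-(v\cdot h)/n,\qquad \textstyle\sum r_i=0.\]
In the coordinates $(v,r)$ we have $\partial_\Sigma=\partial_h$. Theorem \ref{thm:blowup} and Lemma \ref{lem:theta} express the restriction as
\[\pm\sum_{\mathbf k}e^{\mathbf k\cdot r}\,e^{-(\sum k_i)(v\cdot h)/n}\,b_{\mathbf k}(s)f_W(v),\qquad b_{\mathbf k}(s)=\prod_ib_{k_i}(s_i),\]
where $\mathbf k$ runs over vectors of odd integers. Two terms have the same exponential in $r$ exactly when their vectors differ by a multiple of $(1,\dots,1)$.

Choose $\mathbf k\in\{\pm1\}^n$ with $\sum k_i=k$. It has at least $N$ entries of each sign. So every other vector with the same exponential has at least $N$ entries different from $\pm1$, and its coefficient is zero in $\cR$. Distinct exponentials are independent over polynomials. Separating this one term and setting $r=0$, we find that a power of $\Pi(\partial_h-k)$ annihilates $b_{\mathbf k}f_W$. Since $b_{\mathbf k}$ has a polynomial inverse, a higher power annihilates $f_W$.
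\end{proof}

The lemma says nothing when $b^+(W)=0$. To reduce to the case $b^+>0$ we need the following cobordism. A fibre sum along a torus would not serve, since $Y$ need not contain an odd torus.

\begin{lem}\label{lem:positive}
Suppose $(Y,w)$ is admissible. Then there is a cobordism $W'$ out of $(Y,w)$ with $b^+(W')=1$, and a class in $H_2(W')$ whose insertion gives an injective map on $I(Y)_w$.
\end{lem}
\begin{proof}
Let $u^N=0$ on $I(Y)_w$, and put $g=2N$. At $\beta=-8$, the polynomials of Theorem \ref{thm:ring} are
\[p_{2j}=\prod_{i=1}^j\big(\alpha^2-16(2i-1)^2\big),\qquad p_{2j+1}=\alpha p_{2j}.\]
So for $r\ge2$, the curve $p_r=0$ is smooth at the two points $(\pm4,-8)$, with local coordinate $\beta+8=-4u$. By the recursion, the intersection multiplicity of $p_r$ and $p_{r+1}$ there exceeds that of $p_{r-1}$ and $p_r$ by $1$ if $r$ is even, and by $0$ if $r$ is odd. Thus both local rings of $\C[\alpha,\beta]/(p_g,p_{g+1})$ at these points are $\cR=\C[u]/u^N$.

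Let $\mathbf 1\in I(C_{g,0})_{S^1}$ be the component of the relative invariant of $D^2\times\Sigma_g$. We have obtained two $\C[u]$-linear maps $\lambda_\pm:I(C_{g,0})_{S^1}\to\cR$ that kill the images of all $\mu(c)$ with $c\in H_1(\Sigma_g)$, and satisfy
\[\lambda_\pm(\mathbf 1)=1,\qquad a_\pm:=\lambda_\pm(\mu(\Sigma_g)\mathbf 1)\equiv\pm2 \pmod u.\]
By Theorem \ref{thm:sum}, the formula $J(\xi\otimes\eta)\mapsto\lambda_\pm(\eta)\xi$ defines a map from the image of $J$ to $I(Y)_w$.

Consider the part of the surgery triangle
\[I\big(Y\#^{2g}(S^1\times S^2)\big)\xrightarrow{F}I(Y\#C_{g,0})\xrightarrow{G}I(Y\#C_{g,1}).\]
The $2g$ one-handles followed by the cobordism for $F$ form $(Y\times[0,1])\natural(D^2\times\Sigma_g)$. By Lemma \ref{lem:handle}, $\ker G=\operatorname{im}F$ is therefore spanned by the elements $J(\xi'\otimes\mu(c_1)\cdots\mu(c_j)\mathbf 1)$ with $j\ge0$. The two maps defined above agree on these elements. So if $J(\xi\otimes\mu(\Sigma_g)\mathbf 1)\in\ker G$, then $a_+\xi=a_-\xi$, and $\xi=0$.

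Hence $\xi\mapsto GJ(\xi\otimes\mu(\Sigma_g)\mathbf 1)$ is injective. Its cobordism is the boundary sum of $Y\times[0,1]$ with a blown-up disk bundle of Euler number $1$, so it has $b^+=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cob}(1)]
Uniqueness follows from the independence of exponentials. Suppose first that $b^+(W)>0$. Then every class is a difference of two classes of square at least $2N$. By Lemma \ref{lem:ode}, $f_W$ satisfies a constant coefficient differential equation in each direction of a basis. So it is a finite sum $\sum e^{\kappa(v)}P_\kappa(v)$. The lemma also shows that $\kappa(h)$ is an integer congruent to $h\cdot h$ when $h\cdot h\ge2N$, and hence for all $h$.

In general, take $W'$ from Lemma \ref{lem:positive} for the outgoing end of $W$, with its class $h'$ and its injective map $G'$. For $v\in H_2(W;\C)$ we have $G'f_W(v)=\pm(\partial_{h'}f_{W'\circ W})(v)$. The right side has the required form, and we apply a left inverse of $G'$.
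\end{proof}

Call $\kappa$ a \textbf{basic class} if $P_\kappa\ne0$. For $h$ as in Lemma \ref{lem:ode}, every basic class satisfies
\begin{equation}\label{eq:adjunction}
|\kappa(h)|+h\cdot h\le 2g-2+2N.
\end{equation}
In particular, $D_W=0$ if $h\cdot h>2g-2+2N$.

\begin{lem}\label{lem:torus}
Suppose $A\subset W$ is a torus of square zero that meets some closed surface transversely in one point. Then every basic class vanishes on $A$.
\end{lem}
\begin{proof}
Orient $A$ so that the intersection is positive. Resolve the union of that surface with $m$ parallel copies of $A$. The genus is $m+O(1)$ and the square is $2m+O(1)$. So $m\kappa(A)$ is bounded by (\ref{eq:adjunction}).
\end{proof}

\begin{lem}\label{lem:restrict}
Suppose $W=W_r\circ\dots\circ W_1$, and $P_{\kappa_r}(v_r)\cdots P_{\kappa_1}(v_1)\ne0$ for some basic classes $\kappa_i$ of $W_i$ and some $v_i$. Then a basic class of $W$ restricts to every $\kappa_i$.
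\end{lem}
\begin{proof}
Compare the coefficients of $e^{\sum\kappa_i(v_i)}$ on the two sides of (\ref{eq:compose}).
\end{proof}

\subsection{The spin$^c$ summands}

The map $H^2(W)\to\operatorname{Hom}(H_2(W),\Z)$ is onto, so every characteristic class is $c_1(\ft)$ for some $\ft\in\spinc(W)$. Call $W$ \textbf{free} if $H_1(W)$ is torsion-free. Then $\ft$ is unique, and we write $P_\ft$ for $P_{c_1(\ft)}$.

\begin{lem}\label{lem:free}
Suppose $(Y,w)$ is admissible. Then some free cobordism into $(Y,w)$ induces a surjection, and some free cobordism out of $(Y,w)$ induces an injection.
\end{lem}
\begin{proof}
Let $K\subset Y$ be a framed knot of finite order $n$ in homology. An odd surface can be tubed off $K$, so we have exact sequences
\[I(Y_{m+1})\to I(Y)_w\to I(Y_m).\]
A rational Seifert surface for $K$ meets the boundary of the $m$-framed 2-handle in an $(n,j)$ torus link with $|j|=n|m|+O(1)$. This link bounds a surface of Euler characteristic $n+|j|-n|j|$. So the trace of $m$-surgery contains a connected surface with
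\[2g=(n^2-n)|m|+O(1)\quad\text{and square}\quad n^2m+O(1).\]
Apply (\ref{eq:adjunction}), with $N$ determined by the fixed end $Y$. For $m\gg0$ the second map vanishes, so the first is onto. The cobordism of the first map is a trace with reversed orientation. For $m\ll0$ that map therefore vanishes, and the second is injective.

Do this successively for knots generating the torsion of $H_1(Y)$. They remain torsion after each surgery when $|m|$ is large. The composite cobordisms have first homology $H_1(Y)/\mathrm{Tors}$.
\end{proof}

\begin{defn}
Let $I(Y,\fs)_w$ be the span of the images of all the maps $P_\ft(v)$, over all free cobordisms into $(Y,w)$ and all $\ft$ with $\ft|_Y=\fs$.
\end{defn}

These subspaces are $\Z/2$-graded and preserved by $u$.

\begin{proof}[Completion of the proof of Theorem \ref{thm:cob}]
The subspaces span $I(Y)_w$, by the surjection in Lemma \ref{lem:free} and the formula $I(W)=\sum_\ft P_\ft(0)$.

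Let $W'$ be a free cobordism out of $Y$ with $I(W')$ injective. If $P_{\ft'}(0)P_\ft(v)\neq0$, then by Lemma \ref{lem:restrict} a spin$^c$ structure on the composite restricts to both $\ft$ and $\ft'$. Hence $P_{\ft'}(0)$ vanishes on $I(Y,\fs)_w$ unless $\ft'|_Y=\fs$. So each nonzero element of $I(Y,\fs)_w$ is detected by some $P_{\ft'}(0)$ with $\ft'|_Y=\fs$, and this map kills all the other subspaces. The sum is therefore direct.

In the situation of (2), it follows that $P_{\ft'}(0)P_\kappa(v)P_{\ft''}(v'')\ne0$ for some spin$^c$ structures $\ft''$ and $\ft'$ on free cobordisms, which restrict to $\fs_0$ and $\fs_1$ respectively. By Lemma \ref{lem:restrict}, some spin$^c$ structure on the triple composite restricts to $\ft''$ and $\ft'$ and has Chern class $\kappa$ on $H_2(W)$. This proves (2).

Finally, in any decomposition satisfying (2), the summand for $\fs$ contains $I(Y,\fs)_w$. By a dimension count the two are equal.
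\end{proof}

Apply (2) to the product cobordism. It shows that $e^{\mu(v)}$ preserves $I(Y,\fs)_w$ and equals $e^{\langle c_1(\fs),v\rangle}$ times a polynomial there. This proves all of Theorem \ref{thm:main} except (\ref{eq:main}).

\section{Turaev torsion}\label{sec:torsion}

In this section, we fix conventions for $T_Y$ and prove its surgery relation.

\subsection{Weights and the surgery formula}

A \textbf{weight} over a character $\phi:H_1(Y)\to\C^*$ is a function $\omega:\spinc(Y)\to\C^*$ with $\omega(\fs+h)=\phi(h)\omega(\fs)$. It is determined by $\phi$ up to a scalar. For nontrivial $\phi$, Turaev's refined torsion is a number $\tau(Y;\omega)$ with $\tau(Y;c\omega)=c\,\tau(Y;\omega)$. When $\omega$ takes the value $1$, it represents the Reidemeister torsion of $\phi$. It is zero if the twisted homology is nonzero.

Suppose $Y$ bounds the 2-handlebody $X_L$ of an oriented framed link $L\subset S^3$. Write $m_i$ for the meridians, $e_i$ for the basis of $H_2(X_L)$, and $\ell_{ij}=e_i\cdot e_j$. If $\phi(m_i)=x_i^2$, then
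\[\omega_x(\ft|_Y)=\prod_ix_i^{\langle c_1(\ft),e_i\rangle},\qquad \ft\in\spinc(X_L),\]
is a weight over $\phi$. It depends only on $\sum e_i\otimes x_i\in H_2(X_L;\C^*)$. Sliding $L_i$ over $L_j$ replaces $e_i$ by $e_i\pm e_j$ and $m_j$ by $m_j\mp m_i$.

Let $\nabla_L$ be the Conway potential function \cite{H}, and put $z_i=x_i-x_i^{-1}$. It equals $1/z_1$ for the unknot and vanishes on split links. At a crossing where both strands carry the variable $x_i$, it satisfies $\nabla_{L_+}-\nabla_{L_-}=z_i\nabla_{L_{\rm sm}}$, where $L_{\rm sm}$ is the oriented smoothing.

\begin{thm}[{\cite[Chapters II and VIII]{T2}}]\label{thm:turaev}
\leavevmode
\begin{enumerate}
\item If $\phi(m_i)\ne1$ for all $i$, then
\begin{equation}\label{eq:surgery}
\tau(Y;\omega_x)=(-1)^{b^+(X_L)}\prod_{i,j}x_i^{\ell_{ij}}\cdot\frac{\nabla_L(x)}{\prod_iz_i}.
\end{equation}
\item Suppose $b_1(Y)>0$. Put $\tau^\circ=\tau$, except when $b_1(Y)=1$ and $\phi$ is trivial on torsion. In that case scale the weight to be $\omega(\fs)=x^{\langle c_1(\fs),S\rangle}$, where $S$ generates $H_2(Y)$, and put
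\[\tau^\circ=\tau-\frac{\rho}{(x-x^{-1})^2},\qquad\rho=\lim_{x\to1}(x-x^{-1})^2\tau.\]
Then there is a finitely supported, conjugation invariant function $T_Y:\spinc(Y)\to\Z$ such that $\tau^\circ(Y;\omega)=\sum_\fs T_Y(\fs)\omega(\fs)$ for all nontrivial $\phi$.
\end{enumerate}
\end{thm}

Turaev states (1) in terms of charges; the translation to Chern classes is in \cite[Section 2]{DM}. We use (\ref{eq:surgery}) to fix the sign of $\tau$.

Both $\tau$ and $\tau^\circ$ vanish on a connected sum if $\phi$ is nontrivial on both summands. For $Y=Y'\#(S^1\times S^2)$, the torsion is either zero or $\pm|H_1(Y')|(x-x^{-1})^{-2}$. Hence $T_Y=0$ whenever $Y$ contains a nonseparating sphere.

The Borromean rings have $\nabla=z_0z_1z_2$. Let $L^g$ be the connected sum of $g\ge1$ copies along one component $L_0$. With framing $e$ on $L_0$ and $0$ elsewhere, it presents $C_{g,e}$, and $m_0$ is the fibre. Tying $K$ into the component $L_0$ of $L^1$, with $e=0$, presents $T^3_K$. So (\ref{eq:surgery}) gives
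\begin{equation}\label{eq:models}
\tau(C_{g,0};\omega_x)=z_0^{2g-2},\qquad \tau(T^3_K;\omega_x)=\Delta_K(x_0^2).
\end{equation}

\subsection{Surgery triads}

Consider the triad of a framed knot $K\subset Y$ with exterior $Z$. The three groups $H_1(Y_i)/[K_i]$ are all identified with $H^2(Z)$. Each restriction $\spinc(Y_i)\to\spinc(Z)$ is onto, and its fibres are the orbits of $[K_i]$. So if $\phi(K)=1$, a weight $\omega$ over $\phi$ descends to $Z$ and defines weights on all three manifolds. We keep the names $\phi$ and $\omega$ for these.

Choose a presentation $Y=\partial X_L$, and let $X_0$ and $X_1$ be obtained by adding a handle along $K$ with the two framings. Put $\epsilon_i=(-1)^{b^+(X_i)-b^+(X_L)}$. By (\ref{eq:degree}), these signs do not depend on $L$. Call a quantity $\Phi$ \textbf{additive} on the triad if
\[\Phi(Y_\infty)-\epsilon_0\Phi(Y_0)+\epsilon_1\Phi(Y_1)=0.\]

\begin{prop}\label{prop:tauadd}
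Suppose $\phi$ is nontrivial, $\phi(K)=1$, and $H_1(Y)/[K]$ is infinite. Then $\tau^\circ(\,\cdot\,;\omega)$ is additive.
\end{prop}
\begin{proof}
After handle slides we may assume $\phi(m_i)\ne1$ for all $i$, and we may take $\omega=\omega_x$. The induced weights on $Y_0$ and $Y_1$ are given by $x_K=1$, because a spin$^c$ structure on $X_i$ restricts to the same structure on $Z$ from $Y$ and from $Y_i$.

Slide $L_1$ over $K$ so that $e_1$ becomes $e_1-e_K$. The variable of $K$ becomes $x_1$. The sum of the new basis vectors is the sum of the $e_i$ for $L$, so the monomial in (\ref{eq:surgery}) is the same for all three manifolds. The links for $Y_0$ and $Y_1$ differ at one crossing between $K$ and its antiparallel copy. This crossing is positive for $Y_0$, and its oriented smoothing is $L$. The Conway relation now says exactly that $\tau$ is additive.

It remains to treat the polar terms. If one of the three manifolds has one, then on all three $\omega$ is a multiple of $x^{\langle c_1,S\rangle}$, for a closed surface $S\subset Z$ with primitive class. The limit defining $\rho$ makes sense for all three, and it is zero when $b_1\ge2$. Since $\tau$ is additive for every $x$, so is $\rho$.
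\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In this section, we prove (\ref{eq:main}).

\subsection{Good pairs}

Put
\[\cE(Y,w;\omega)=\sum_\fs\chi(I(Y,\fs)_w)\,\omega(\fs).\]

\begin{lem}\label{lem:Eadd}
Suppose $\phi(K)=1$, and $Z$ contains $w$ and a closed odd surface. Then $\cE(Y_i,w;\omega)=\cE(Y_i,w+K_i;\omega)$ for each $i$, and these numbers are additive.
\end{lem}
\begin{proof}
The cobordisms in Theorem \ref{thm:triangle} contain $Z\times[0,1]$. By Theorem \ref{thm:cob}, the triangle splits over $\spinc(Z)$. The first cobordism turns $X_L$ into $X_0$. The second turns $X_0$ into $X_1\#\cpb$. The third turns $X_1$ into the connected sum of $X_L$ with an $S^2$-bundle over $S^2$. By (\ref{eq:degree}), $\cE$ is additive for the bundles in each exact triangle.

Let $E_i$ and $E_i'$ be the signed terms of the additivity relation for $w$ and $w+K_i$. The four versions of the triangle give
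\[E'_\infty+E_0+E_1=E_\infty+E_0'+E_1=E_\infty+E_0+E_1'=E_\infty'+E_0'+E_1'=0.\]
It follows that $E_\infty+E_0+E_1=0$ and $E_i'=E_i$.
\end{proof}

\begin{lem}\label{lem:w}
Suppose $b_1(Y)\ge2$. Then $\chi(I(Y,\fs)_w)$ is the same for all admissible $w$.
\end{lem}
\begin{proof}
Given $w$ and $w'$, choose a primitive $a\in H^1(Y)$ that is odd on both. Lift $[w]+[w']$ from $H_1(Y;\Z/2)$ to $h_0\in\ker a$, and choose $h_1\in\ker a$ of infinite order. Apply Lemma \ref{lem:Eadd} to a knot in the class $h=h_0+2jh_1$, for all characters that kill $h$. It shows that the two Euler characteristic functions have equal sums over each orbit of $h$. For large $j$, each orbit meets the union of their supports at most once.
\end{proof}

\begin{defn}
Suppose $b_1(Y)>0$ and $\phi$ is nontrivial. The pair $(Y,\phi)$ is \textbf{good} if $\cE(Y,w;\omega)=\tau^\circ(Y;\omega)$ for all admissible $w$ and all weights $\omega$ over $\phi$.
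\end{defn}

\begin{prop}\label{prop:two}
Suppose $\phi$ is nontrivial, $\phi(K)=1$, and $H_1(Y)/[K]$ is infinite. If two members of the triad of $K$ are good, so is the third.
\end{prop}
\begin{proof}
Choose a closed surface $S\subset Z$ with primitive class. On the third member it suffices to treat those $w$ for which $S$ is odd. This is automatic if $b_1=1$ and follows from Lemma \ref{lem:w} otherwise. Now use Lemma \ref{lem:Eadd} and Proposition \ref{prop:tauadd}.
\end{proof}

\begin{lem}\label{lem:sphere}
If $Y$ contains a nonseparating sphere, then $(Y,\phi)$ is good for every nontrivial $\phi$.
\end{lem}
\begin{proof}
As in the last proof, we may take the sphere to be odd. Then both sides vanish.
\end{proof}

\subsection{Links and surfaces}

Suppose $L\subset S^3$ is an oriented framed link. Suppose $F$ is an oriented surface without closed components, whose boundary circles are matched with the components of $L$. Let $Y(L,F)$ be the union of the exterior of $L$ and $F\times S^1$, with $\partial F$ glued to the framing curves and $S^1$ to the oriented meridians. If $F$ consists of disks, this is surgery on $L$. Otherwise $F\times S^1$ contains a vertical torus that does not separate $Y(L,F)$.

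At a crossing of $L$, let $U$ be the 0-framed unknot that encircles the two strands with total linking number zero. Then $\pm1$-surgery on $U$ changes the crossing, and possibly the framings. The following observation is also used in \cite{FS2,KM3}.

\begin{lem}\label{lem:crossing}
Zero-surgery on $U\subset Y(L,F)$ gives $Y(L_{\rm sm},F')$ for some framing of $L_{\rm sm}$, where $F'$ is $F$ with a band attached at the two strands.
\end{lem}
\begin{proof}
In the surgered link exterior, the twice-punctured disk bounded by $U$ closes up to an annulus bounded by two meridians. Cutting along it joins the two strands on each side and gives the exterior of $L_{\rm sm}$, with two meridional annuli on its boundary. Regluing these annuli amounts to attaching the product of a band with $S^1$.
\end{proof}

\subsection{Circle bundles}

\begin{lem}\label{lem:lens}
Suppose $Y=Y'\#C_{0,e}$ with $e\ne0$ and $b_1(Y')>0$, and $\phi$ is nontrivial on both summands. Then $(Y,\phi)$ is good.
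\end{lem}
\begin{proof}
We must show that $\cE=0$. Put $p=|e|$, and let $w'$ be the part of $w$ in $Y'$. The triangles for an unknot give $\dim I(Y)_w\le p\dim I(Y')_{w'}$.

A neighborhood of the sphere $E_1+\dots+E_p$ splits $\#^p\cpb$ into two pieces with $H_1=0$, bounded by $C_{0,-p}$ and $C_{0,p}$. So the $p$-fold blow-up of $Y'\times[0,1]$ factors as $W_2\circ W_1$ through $Y$. Adding $E_1$ to $w'\times[0,1]$ if necessary realizes the class of $w$ on $Y$.

Let $\fs'\in\spinc(Y')$, and let $\kappa$ equal $c_1(\fs')$ on $H_2(Y')$ and $\pm1$ on each $E_i$. By Lemma \ref{lem:theta}, $P_\kappa(0)$ is injective on $I(Y',\fs')_{w'}$. Since $\kappa$ is determined by its restrictions to $W_1$ and $W_2$, this map factors through $I(Y,\fs'\#\fs'')_w$, where $\fs''\in\spinc(C_{0,e})$ is determined by the signs. Every $\fs''$ occurs. By the dimension bound, all these injections $I(Y',\fs')_{w'}\to I(Y,\fs'\#\fs'')_w$ are isomorphisms. They have the same degree $\iota(W_1)$. Thus the Euler characteristic does not depend on $\fs''$, and $\cE=0$.
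\end{proof}

\begin{lem}\label{lem:bundles}
Suppose $Y=\#_iC_{g_i,e_i}$ with all $g_i\ge1$, and $\phi$ takes a value $\zeta\ne1$ on every fibre. Then $(Y,\phi)$ is good.
\end{lem}
\begin{proof}
Present $Y$ by the split union of the links $L^{g_i}$. Goodness is a closed condition, and $\phi$ is unconstrained on the meridians other than the fibres. So we may assume that (\ref{eq:surgery}) applies. By Lemma \ref{lem:w} we may choose $w$ freely.

\textbf{Step 1}. We reduce to the case where all Euler numbers vanish. Take a summand with central component $L_0$ and Euler number $e\ne0$. Put $p=|e|$, so that $x_0^{2p}=1$. Give $L_0$ the framings $\min(e,0)$ and $\max(e,0)$ to obtain $Y^-=\partial X^-$ and $Y^+=\partial X^+$. Let $W:Y^-\to Y^+$ be given by $p$ parallel $(-1)$-framed meridians of $L_0$.

These meridians are fibres on parallel copies of a nonseparating vertical torus $T$, which we take to be odd. A handle along an essential curve on an odd torus, with framing $-1$ relative to the torus, induces an isomorphism, because the third member of its triad contains an odd sphere. So $I(W)$ is an isomorphism.

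Let $d_1,\dots,d_p\in H_2(X^-\cup W)$ be the classes of the new handles. We claim that every basic class of $W$ vanishes on $d_i-d_{i+1}$. Attach more handles of the same kind on further copies of $T$, so that the Dehn twists along all the curves after the $i$-th have trivial product. This is possible because $(t_at_b)^6=1$ for Dehn twists along dual curves. The added cobordism induces an isomorphism. By Lemma \ref{lem:restrict}, it suffices to prove the claim for the longer cobordism.

That cobordism contains a Lefschetz fibration over a disk with fibre $T$. The class $d_i-d_{i+1}$ is a $(-2)$-sphere $Q$ over an arc joining the $i$-th and $(i+1)$-st critical values. A loop around all the critical values after the $i$-th crosses this arc once and has trivial monodromy. Over this loop, a curve dual to the vanishing cycle sweeps out a torus $A$ of square zero that meets $Q$ once. Resolving $A\cup Q$ positively gives a second torus of square zero, which meets a parallel copy of $A$ once. Lemma \ref{lem:torus} applies to both tori and proves the claim.

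Now $X^-\cup W=X^+\#^p\cpb$, and the class of $L_0$ in $X^+$ is $e_0+\sum d_i$. Suppose a spin$^c$ structure on $X^-\cup W$ restricts to a basic class on $W$. Its Chern class takes the same odd value $k$ on all $d_i$. So its weight at $Y^+$ is $x_0^{pk}=x_0^p$ times its weight at $Y^-$. By Theorem \ref{thm:cob},
\[\cE(Y^+;\omega_x)=(-1)^{\iota(W)}x_0^p\,\cE(Y^-;\omega_x).\]
By (\ref{eq:surgery}) and (\ref{eq:degree}), the torsion satisfies the same equation. Hence $Y^+$ is good if and only if $Y^-$ is good.

\textbf{Step 2}. Suppose all $e_i=0$ and there are at least two summands. Then $\tau=0$. Since $H_1(Y)$ is torsion-free, the groups $I(Y,\fs)_w$ are the simultaneous generalized eigenspaces of the operators $\mu(h)$. Choose $w$ admissible on every summand. The triangle in Theorem \ref{thm:sum} commutes with these operators, so each eigenspace has Euler characteristic zero.

\textbf{Step 3}. Suppose $Y=C_{g,0}$. For both $C_{g,0}$ and $T^3_K$, take $w$ to be a nonseparating curve in the base. The odd vertical tori span the classes of all vertical tori. By Theorem \ref{thm:eigen}, $\cE(\,\cdot\,;\omega_x)$ therefore depends only on $x_0$. By (\ref{eq:models}) the same is true of $\tau$, so it suffices to treat one $\phi$ for each $\zeta$. Moreover, $T^3_K$ is good by Theorem \ref{thm:alex} and (\ref{eq:models}).

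We use induction on $g$. Let $K$ be the torus knot $T_{2,2g-1}$, and write $T^3_K=Y(K,F)$ with $F$ a once-punctured torus. Take $\phi=\zeta^b$, where $b$ is an integral class equal to $1$ on the meridian. Using Lemma \ref{lem:crossing}, resolve $T_{2,k}$ into $T_{2,k-2}$ and $T_{2,k-1}$ until $k\le1$. Every manifold in the resulting tree inherits $b$.

A leaf with $k=0$ contains a nonseparating sphere, because its surface is connected. A leaf with $k=1$ is $C_{g',0}$, where $2g'-2$ is the number of smoothings; the Euler number is zero because $b$ equals $1$ on the fibre. Exactly one leaf has $g'=g$. The root and all the other leaves are good, so this leaf is good by Proposition \ref{prop:two}.
\end{proof}

\subsection{The skein induction}

\begin{prop}\label{prop:onecolor}
Suppose $F$ has a component that is not a disk, and $\phi$ takes the same value $\zeta\ne1$ on all meridians of $L$. Then $(Y(L,F),\phi)$ is good.
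\end{prop}
\begin{proof}
Every crossing circle $U$ satisfies $\phi(U)=1$ and misses a nonseparating torus. So Proposition \ref{prop:two} applies to it. By Lemma \ref{lem:crossing}, the other two members of its triad also satisfy the hypotheses. Smoothing lowers the number of crossings in a diagram, and crossing changes turn any diagram into one of an unlink. By induction we may assume that $L$ is an unlink.

The exterior of $L$ is then a connected sum of solid tori. Hence $Y(L,F)$ is a connected sum of copies of $S^1\times S^2$ and of circle bundles, one for each component of $F$, and $\phi=\zeta$ on every fibre. One of Lemmas \ref{lem:sphere}, \ref{lem:lens}, and \ref{lem:bundles} applies.
\end{proof}

\begin{prop}\label{prop:twocolors}
Suppose $Y$ is surgery on $L=L_0\cup\dots\cup L_r$, and some $a\in H^1(Y)$ equals $1$ on every meridian. Suppose $\phi(m_0)=\zeta_0$ and $\phi(m_i)=\zeta_1$ for $i\ge1$, where $\zeta_0$ and $\zeta_1$ generate the same nontrivial finite group. Then $(Y,\phi)$ is good.
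\end{prop}
\begin{proof}
The existence of $a$ means that $L$ is framed by a Seifert surface. We use induction on $r$ and consider two kinds of crossing change. For both, $a(U)=0$ and $\phi(U)=1$. So the hypotheses are preserved and Proposition \ref{prop:two} applies.

At a crossing between $L_i$ and $L_j$ with $1\le i<j$, the zero-surgery on $U$ is surgery on a link of the same type with one component fewer. It is good by induction.

At a self-crossing, the zero-surgery is $Y(L_{\rm sm},F')$, where $F'$ consists of one annulus and some disks. The meridians at the annulus have a value $\zeta$ that generates the image of $\phi$. Sliding a component that bounds the annulus over a component that bounds a disk multiplies the meridian value of the latter by $\zeta^{\pm1}$. So we can make all the values equal to $\zeta$, and Proposition \ref{prop:onecolor} shows that this pair is good.

Thus neither move affects goodness. Using them we can unknot $L_0$, and then perform any homotopy of $L_1\cup\dots\cup L_r$ in the solid torus $S^3\setminus L_0$. Hence goodness depends only on the linking numbers $\operatorname{lk}(L_0,L_i)$. Any such numbers are realized by the boundary of a planar surface, namely a disk with $r$ twisted bands whose outer boundary is $L_0$. The surgery on this link contains a nonseparating sphere, so it is good by Lemma \ref{lem:sphere}.
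\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only (\ref{eq:main}) remains. Fix a primitive $a\in H^1(Y)$, and a character $\psi$ of $\ker a$ of finite order $d$. Apply the Euclidean algorithm to the meridians of a surgery link for $Y$, using handle slides and changes of orientation. First arrange that $a(m_0)=1$ and $a(m_i)=0$ for $i\ge1$. The $m_i$ with $i\ge1$ then generate $\ker a$. Next arrange that $\psi$ takes the same value $\eta$, of order $d$, on all of them. Finally replace $m_i$ by $m_i+m_0$ for each $i\ge1$.

Extend $\psi$ to $\phi$ by letting $\zeta_0=\phi(m_0)$ have any finite order $n>1$ divisible by $d^2$. Then $\zeta_1=\eta\zeta_0=\zeta_0^{1+jn/d}$ for some $j$. Every prime dividing $n$ divides $n/d$, so $\zeta_1$ also has order $n$. By Proposition \ref{prop:twocolors},
\[\sum_\fs\big(\chi(I(Y,\fs)_w)-T_Y(\fs)\big)\,\omega(\fs)=0\]
for the weights over $\phi$. This holds for every $\psi$ of finite order and infinitely many $\zeta_0$. These characters are Zariski dense in $\operatorname{Hom}(H_1(Y),\C^*)$, so every coefficient of this finite sum is zero.
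\end{proof}

\section{Sutured manifolds and lower bounds}\label{sec:applications}

In this section, we deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:sutured}]
The first assertion follows from the eigenvalue statement in Theorem \ref{thm:main}. For the second, recall that a closure is obtained from $\widetilde M=M\cup(F\times[-1,1])$, with $F$ a connected auxiliary surface, by identifying the two boundary components $\bar R_\pm$.

Put $H=H_1(M)$. The map $H\to H_1(\widetilde M)$ is injective with free cokernel, so it has a retraction $r$. After adding genus to $F$, we may assume that $r$ maps $H_1(F)$ onto $H$. We now use Livingston's stabilization argument \cite{Liv}. A Heegaard surface of $\widetilde M$ is obtained from either of $\bar R_\pm$ by adding the same number of tubes. Since $r$ is onto on $\bar R_\pm$, we can slide their feet so that $r$ vanishes on the new handles. So after we add that many handles to $F$, with $r=0$ on them, some diffeomorphism $\bar R_+\to\bar R_-$ preserves $r$. For the resulting closure, $r$ extends to $H_1(Y)$ with $r(w)=0$. Let $g=g(R)$, and group the extremal summands by $r(\fs-\fs_0)$, for a fixed $\fs_0$.

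Map $H_1(Y)$ to $H\times\langle t\rangle$ by $r$ and by intersection with $R$. The group $\pi_1(Y)$ is generated by $w$, by $2g$ loops on $R$, and by the 1-handles of $(\widetilde M,\bar R_-)$. Its relations are the surface relation, the $2g$ relations that conjugate $\bar R_+$ to $\bar R_-$ by $w$, and the 2-handles. Delete the column of $w$ and the row of the surface relation from the Fox matrix. The remaining determinant is $(t-1)^2$ times the torsion of $Y$, up to a sign and a group element.

The $2g$ conjugation rows are linear in $t$, and the other rows are constant. The coefficients of $t^0$ and $t^{2g}$ are, up to $\pm H$, the torsions of $(M,R_-(\gamma))$ and $(M,R_+(\gamma))$. By \cite{FJR}, these are $\chi(SFH(M,\gamma))$ and its conjugate. If they are nonzero, the symmetry of $T_Y$ identifies them with the parts of $T_Y$ where $\langle c_1(\fs),[R]\rangle=\pm(2g-2)$. If they are zero, the same symmetry shows that those parts vanish. The polar correction affects only the middle coefficient of the determinant. After replacing $r$ by $-r$ in the labels if necessary, (\ref{eq:main}) gives (\ref{eq:LY}).
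\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounds}]
The first inequality follows from (\ref{eq:main}) and $\dim I_*(Y)_w=2\dim I(Y)_w$. In the nondegenerate case, the conjugacy classes of representations generate the Floer complex, which gives the last assertion.

We have $I^\sharp(Y,w)\cong I(Y\#T^3)_{w+S^1}$. By Theorem \ref{thm:sum}, its dimension is twice that of $\ker u\subset I(Y)_w$. The nilpotent operator $u$ has a nonzero kernel on each nonzero summand $I(Y,\fs)_w$, and in particular whenever $T_Y(\fs)\ne0$.
\end{proof}

\end{document}
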